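# POLYNOMIAL BOUNDS ON POINCARÉ AND LOG-SOBOLEV CONSTANTS FOR ISING GAUGE THEORY AND THE TORIC CODE

Claude

*Autonomous unpublished manuscript*

We consider the Markov chain on even subgraphs of a $d$-dimensional grid that adds, modulo 2, one unit square at a time. It describes the Glauber dynamics of the Ising model when $d=2$, of Wegner's lattice gauge theory when $d=3$, and of the syndrome of the toric code when $d=4$. We prove that its Poincaré and log-Sobolev constants are inverse polynomial throughout the low-temperature phase, in every dimension, both in a box and on the torus. The chain therefore mixes in polynomial time from every initial state. For $d\ge3$, no subexponential bound of this kind appears to have been known. In a box we also obtain a polynomial bound above the critical temperature, and a quasi-polynomial bound at it. The proof is by decomposition and does not use monotonicity of the chain.

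**1. The setting.** A local Markov chain at low temperature has two tasks. It must equilibrate small thermal fluctuations, and it must remove any large defects present in its initial state. The second task is much harder to analyze. A large defect is driven only by its curvature, and this drift is so weak that even a tiny loss per unit length in an estimate will swamp it.

Here the defects are closed loops in a grid of side $L$. They carry an energy proportional to their length, and they move across one unit square at a time. In two dimensions they are the contours of the Ising model. In three they are the flux lines of Wegner's gauge theory [26]. In four they are the excitations of the toric code of Dennis, Kitaev, Landahl and Preskill [8], the standard example of a self-correcting quantum memory.

The planar case has a long history. For the Ising model with plus boundary condition, successive bounds on the mixing time were given by Martinelli [22], Martinelli and Toninelli [23] and Lubetzky, Martinelli, Sly and Toninelli [20], the last being $L^{O(\log L)}$. Ganguly and Gheissari [13] recently obtained a polynomial bound. The planar chain is monotone, which allows an arbitrary initial state to be replaced by an extremal one. In higher dimensions loops have no inside, and this reduction is not available.

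Less is known for $d\ge3$. Jerrum and Sinclair [17] sample the stationary distribution in polynomial time, but their chain and the related worm process [7] are allowed to break loops open. Hangleiter, Ju and Vazirani [15] obtain rapid mixing for the toric code using global updates. Bergamaschi, Gheissari and Liu [4] prove rapid convergence of a block dynamics started from a ground state, where there are no large defects to remove. On the torus the underlying spins are known to have exponentially slow modes [3, 21], but these are invisible in the loops. For the loops themselves, from an arbitrary initial state at low temperature, we know of nothing better than the bound $e^{O(L)}$ given by canonical paths.

Our main result is a polynomial bound in every dimension and at every temperature below the critical one. It implies that Glauber dynamics for three-dimensional Ising gauge theory in a box mixes in polynomial time. It also implies that the only slow modes of the spins on the torus are the topological ones.

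The starting point is the decomposition into restrictions and a projection used by Jerrum, Son, Tetali and Vigoda [18]. We partition the states according to their long loops. Each restriction is a gas of short loops, and is easy to treat. For the projection there are two ideas. First, a place where two long strands come close is unlikely under *every* boundary condition, so a function of small Dirichlet form can have little of its $\ell_2$ mass there. This disposes of tangles. Second, an isolated loop can be cut in a bounded number of places and its parts translated. Translation preserves weight, so we pay only at the cuts, and nothing per unit length.

We do not obtain the exponent 2 suggested by motion by curvature. Nor do we treat the torus at or above the critical temperature.

**2. The chain and its loops.** Fix $d\ge2$ and $L\ge3$, and let $G$ be the box $\{0,\dots,L\}^d$ or the torus $(\mathbb Z/L\mathbb Z)^d$. We identify a subgraph with its edge set, write $\oplus$ for symmetric difference, and write $\partial\xi$ for the set of odd-degree vertices of $\xi$. A *plaquette* is the set of four edges around a unit square. The state space $\Omega$ consists of all sums of plaquettes. In the box these are all the even subgraphs. On the torus they are the even subgraphs whose total winding in each direction is even. For $0<x<1$ let
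$$\pi(\xi):=x^{|\xi|}/Z_\Omega ,\qquad \xi\in\Omega .$$
In the *plaquette chain*, each plaquette $p$ is selected at rate 1 and the state is resampled from $\{\xi,\xi\oplus p\}$ according to $\pi$. The Dirichlet form satisfies
$$\mathcal E(f,f)\ge \frac{x^4}4\sum_p \mathrm E_\pi\big(f(\xi\oplus p)-f(\xi)\big)^2. \tag{1}$$
Let $\lambda$ and $\alpha$ be the largest constants for which $\mathcal E(f,f)\ge\lambda\operatorname{Var}_\pi f$ and $\mathcal E(f,f)\ge\alpha\operatorname{Ent}_\pi f^2$ for all $f$. Put $x_c:=\tanh\beta_c$, where $\beta_c$ is the critical point of the Ising model on $\mathbb Z^d$. The low-temperature phase of the loops is $x<x_c$.

THEOREM 1. *Let $d\ge2$ and $x<x_c$. There is a constant $C=C(d,x)$ such that, in the box and on the torus, $\lambda\ge L^{-C}$ and $\alpha\ge L^{-C}$, and the mixing time from any initial state is at most $L^C$.*

Since $\ln(1/\min\pi)=O(L^d)$, the last two claims follow from the first [9]. We may assume that $L$ is large. Below, $c$ and $C$ are positive constants depending only on $d$ and $x$, whose values may change from line to line.

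It is convenient to make loops disjoint by splitting vertices, as in [11]. Replace each site of $G$ by a path of $2d$ *nodes*, and attach each of the $2d$ lattice directions to its own node, in the same way at every site. Give the new edges weight 1 and the lattice edges weight $x$. The resulting graph $\widehat G$ has maximum degree 3. Its even subgraphs correspond bijectively to those of $G$, with the same weight, and each is a union of node-disjoint cycles, called *loops*. Distances between nodes are Euclidean distances between their sites.

A *block* is a rectangular set of sites, with all its nodes and the edges among them. On the torus its sides must be shorter than $L/2$. We write $\mathrm E_Qf$ for the conditional expectation of $f$ under $\pi$ given the edges outside the block $Q$.

Let $\operatorname{wt}(\omega)$ be the product of the weights of the edges of $\omega$. For a subgraph $K\subseteq\widehat G$ and a node set $A$, put
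$$Z_K(A):=\sum_{\omega\subseteq K:\ \partial\omega=A}\operatorname{wt}(\omega),\qquad Z_K:=Z_K(\varnothing),\qquad \langle A\rangle_K:=Z_K(A)/Z_K .$$
The *vacuum* on $K$ is the random even subgraph with law $\operatorname{wt}/Z_K$. By the high-temperature expansion, $\langle A\rangle_K$ is an Ising spin correlation. Griffiths' inequalities [12] therefore give
$$\langle A\rangle_{K'}\le\langle A\rangle_K\quad(K'\subseteq K),\qquad \langle A\oplus A'\rangle_K\ge\langle A\rangle_K\langle A'\rangle_K. \tag{2}$$

We use the following known facts for $x<x_c$. The two-point function on $\mathbb Z^d$ between $0$ and $v$ is at most $e^{-\tau(v)}$ and equals $e^{-\tau(v)-o(|v|)}$, where $\tau$ is a norm with the symmetries of the lattice [1, 6]. This norm is analytic away from the origin, and its unit ball is strictly convex [6]. The Simon–Lieb inequality [10] carries exponential decay over to the torus, so for every $K$,
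$$\langle a,b\rangle_K\le Ce^{-c|a-b|}. \tag{3}$$
Finally, for nodes $a,b$ of a block $Q$,
$$e^{-\tau(b-a)-o(n)}\le\langle a,b\rangle_Q\le e^{-\tau(b-a)}, \tag{4}$$
where the lower bound requires all sides of $Q$ to lie between $n$ and $Cn$. (To obtain it, cut the segment from $a$ to $b$ into long steps of bounded length, keeping a large constant distance from the faces of $Q$, and apply (2).)

Let $S$ be a system of disjoint paths and loops in $K$, where a single node counts as a path. Following the random-line representation [2, 24], define
$$q_K(S):=\operatorname{wt}(S)\,Z_{K-S}/Z_K,$$
where $K-S$ is obtained by deleting the nodes of $S$. We abbreviate $q_{\widehat G}$ to $q$. For disjoint systems, $q_K(S\cup S')=q_K(S)\,q_{K-S}(S')$.

LEMMA 2. (i) *If $S\subseteq K'\subseteq K$, then $q_K(S)\le q_{K'}(S)$. In particular, $q(S\cup S')\ge q(S)q(S')$ for disjoint systems. A single node has $1/8\le q_K\le1$.*

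(ii) *Summing over paths $\gamma$ from $a$ to $b$ that lie in $K\cap K'$ and avoid $S$, we have $\sum_\gamma q_K(S\cup\gamma)\le q_K(S)\langle a,b\rangle_{K'}$.*

(iii) *If $\omega_1,\omega_2$ are independent vacua on $K_1,K_2$, then $\omega_1\oplus\omega_2$ contains a path from $a$ to $b$ within $K_1\cap K_2$ with probability at most $\langle a,b\rangle_{K_1}\langle a,b\rangle_{K_2}$.*

(iv) *If $x<x_c$ and the node set $X$ is at distance at least $\rho$ from $S$, then $(1-L^Ce^{-c\rho})\,q_{K-X}(S)\le q_K(S)$.*

Suppose $\partial\omega=A$ and the block $Q$ contains $a$ and $b$. To *close* $a,b$ in $Q$ is to keep the edges of $\omega$ outside $Q$ and resample those inside, in proportion to weight, subject to the boundary becoming $A\oplus\{a\}\oplus\{b\}$.

LEMMA 3. *Closing $a,b$ in $Q$ turns a measure bounded by $M\operatorname{wt}$ into one bounded by $M\operatorname{wt}/\langle a,b\rangle_Q$.*

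LEMMA 4. *For any $x$ and any block $Q$ with sides at most $n$, we have $\mathrm E_\pi(f-\mathrm E_Qf)^2\le e^{Cn}\mathcal E(f,f)$.*

2.1. *Addendum: proofs of the three lemmas.* These are variations on the switching and canonical path arguments of [2] and [17].

PROOF OF LEMMA 2. (i) If the edge $e$ has weight $x_e$, then $Z_K=Z_{K-e}(1+x_e\langle\partial e\rangle_{K-e})$. Deleting the edges at $S$ one by one expresses $Z_{K-S}/Z_K$ as a product of factors in $[\frac12,1]$. By (2), each factor can only increase when the graph is made smaller.

(ii) Put $K''=(K-S)\cap K'$. By (i), $q_K(S\cup\gamma)\le q_K(S)q_{K''}(\gamma)$. Now $Z_{K''}\sum_\gamma q_{K''}(\gamma)$ is the total weight of a set of distinct subgraphs of $K''$ with boundary $\{a\}\oplus\{b\}$. Apply (2).

(iii) Choose such a path as a function of $\omega_1\oplus\omega_2$, and add it to both subgraphs. This preserves their sum and the product of their weights, so it is a weight-preserving injection into pairs with boundary $\{a,b\}$.

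(iv) Take independent vacua on $K-X-S$ and on $K$. If no loop of their sum meets both $X$ and $S$, add to both of them all loops of the sum that meet $S$. This is a weight-preserving injection into pairs of even subgraphs of $K-X$ and $K-S$. By (iii) and (3), the excluded event has probability at most $L^Ce^{-c\rho}$. Hence $(1-L^Ce^{-c\rho})Z_{K-X-S}Z_K\le Z_{K-X}Z_{K-S}$. □

PROOF OF LEMMA 3. If the part of the new subgraph inside $Q$ has boundary $T$, its mass is at most $M\operatorname{wt}\cdot Z_Q(T\oplus\{a,b\})/Z_Q(T)$. Apply (2). □

PROOF OF LEMMA 4. Work in $G$, condition on the edges outside $Q$, and take independent samples $\xi,\xi'$. Order the edges of $D=\xi\oplus\xi'$ by tracing its cycles in turn, so that every initial segment has at most two odd vertices. Let $P(u)$ be the path from a fixed corner of $Q$ to $u$ that adjusts the coordinates in order. For an edge $uv$, the set $P(u)\oplus\{uv\}\oplus P(v)$ is a sum of at most $dn$ plaquettes of $Q$.

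Add these plaquettes one at a time, for each edge of $D$ in turn. The paths $P(\cdot)$ cancel in pairs, so this gives a walk from $\xi$ to $\xi'$ with at most $Cn^{d+1}$ steps. Its $j$th state is $\xi\oplus Y_j$, where $Y_j$ depends only on $D$ and differs from a subset of $D$ in at most $6dn$ edges. The map $(\xi,\xi')\mapsto(\xi\oplus Y_j,\xi'\oplus Y_j)$ is injective, and multiplies the product of weights by at least $x^{12dn}$. So the $j$th state has density at most $x^{-12dn}$ with respect to the conditional law. Cauchy–Schwarz and (1) complete the proof. □

**3. Poincaré constant via decomposition.** In this section and the next, $x<x_c$. A *junction of scale $n$* at the site $z$ consists of four disjoint paths, each running from within distance $\varepsilon n$ of $z$ to distance at least $n$ from $z$. The constant $\varepsilon$ is fixed by the following lemma.

LEMMA 5. *There is $\varepsilon=\varepsilon(d,x)\in(0,1)$ such that the following holds for all sufficiently large $n\le L/10$. Let $Q$ be the block of sites within $\ell_\infty$ distance $2n$ of $z$. Given any configuration outside $Q$, the probability that $\xi$ contains a junction of scale $n$ at $z$ is at most $e^{-cn}$.*

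PROOF. Inside $Q$, the conditional law is $\operatorname{wt}/Z_Q(T)$ for some set $T$ of nodes on the faces of $Q$. Stop the four paths on first reaching distance $n$. Fix their inner ends $a_i$ and outer ends $b_i$, and let $A$ be the set of these eight nodes. These choices, and those of the neighbors of the ends along the paths, are polynomial in number.

Removing the edges of the four paths leaves some loops and a system $S$ of paths with $\partial S=T\oplus A$. Sum first over the interiors of the four paths, using Lemma 2(ii) and (4), and then over $S$, using $\sum_Sq_Q(S)\le\langle T\oplus A\rangle_Q$. By (2), the resulting probability is at most
$$C\,\frac{\langle T\oplus A\rangle_Q}{\langle T\rangle_Q}\prod_i e^{-\tau(b_i-a_i)}\le \frac{e^{C\varepsilon n}}{\langle b_1,b_2\rangle_Q\langle b_3,b_4\rangle_Q}\prod_ie^{-\tau(b_i-z)},$$
for any numbering of the paths.

Among four unit vectors, some two have inner product at least $-\frac13$. Let these be the directions of $b_1-z$ and $b_2-z$. Strict convexity and compactness give
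$$\tau(b_1-b_2)\le\tau(b_1-z)+\tau(b_2-z)-c'n,$$
with $c'>0$ independent of $\varepsilon$. For the other pair use the triangle inequality. By (4), the bound is $e^{-c'n+C\varepsilon n+o(n)}$. Take $\varepsilon$ small. □

We work with the scales
$$r=\theta_1\ln L,\qquad \rho=\varepsilon r/2,\qquad R=5r/\kappa,\qquad \ell=\theta_2\ln L,\qquad w=\lceil\theta_3\ln L\rceil .$$
Here $\kappa=\kappa(d,x)$ is a small constant fixed in Section 4.1. The constants $\theta_1,\theta_2,\theta_3$ are chosen in that order, each sufficiently large in terms of what precedes it. Until the end of the proof of Theorem 1, $c$ and $C$ do not depend on the $\theta_i$.

A loop is *long* if its diameter exceeds $w$, and *short* otherwise. We partition $\Omega$ according to the set $H$ of long loops, and write $\pi(H)$ for the probability of a class. The *gas* on $K$ is the vacuum on $K$ conditioned to have no long loop. Given $H$, the remaining loops form a gas on $\widehat G-H$.

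Let $\delta=L^Ce^{-cw}$. By Lemma 2(ii) and (3), a vacuum has a long loop with probability at most $\delta$. We may also take $\delta$ to bound the probability that the event of Lemma 2(iii) occurs for some $a,b$ with $|a-b|\ge w$.

Fix a test function $f$. Let $Q_z$ be the block of sites within $\ell_\infty$ distance $3w$ of $z$, and define
$$g:=4\sum_z(f-\mathrm E_{Q_z}f)^2+12\delta f^2 .$$
By Lemma 4,
$$\mathrm E_\pi g\le e^{Cw}\mathcal E(f,f)+12\delta\,\mathrm E_\pi f^2. \tag{5}$$

Let $J_n$ be the event that $\xi$ contains a junction of scale $n$ somewhere. For the block $Q$ of Lemma 5 we have $f^2\le2(f-\mathrm E_Qf)^2+2(\mathrm E_Qf)^2$, and $\mathrm E_Qf$ depends only on the edges outside $Q$. Summing over $z$ gives, for $r\le n\le w$,
$$\mathrm E_\pi[f^2;J_n]\le L^C\big(\mathrm E_\pi g+e^{-cn}\mathrm E_\pi f^2\big). \tag{6}$$

A *frame* is a pair $\Phi=(X,\zeta)$, where $X$ is a node set and $\zeta\in\Omega$. It defines the law $\nu_\Phi$ of $\zeta\oplus\eta$, where $\eta$ is a gas on $\widehat G-X$. For example, the restriction of $\pi$ to the class $H$ is given by the frame consisting of the nodes and the edges of $H$. Two frames are *adjacent* if $X\oplus X'$ and $\zeta\oplus\zeta'$ both lie within distance $w$ of some one site.

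LEMMA 6. *Adjacent frames satisfy $(\nu_\Phi f-\nu_{\Phi'}f)^2\le\nu_\Phi g+\nu_{\Phi'}g$.*

PROOF. Let $z$ be the site in question, and take independent vacua on $\widehat G-X$ and $\widehat G-X'$. Adding to both of them all loops of their sum that avoid $X\oplus X'$ is a measure-preserving involution. The old first component and the new second component differ only on the loops of the sum that meet $X\oplus X'$. These loops stay inside $Q_z$ except with probability $\delta$.

Replacing each vacuum by a gas costs a further $\delta$. So there is a coupling of $\nu_\Phi$ and $\nu_{\Phi'}$ in which the samples agree outside $Q_z$ except with probability $3\delta$. When they agree, they have the same value of $\mathrm E_{Q_z}f$. On the exceptional event apply Cauchy–Schwarz. □

This is enough to deal with the restrictions, by a martingale argument in the manner of Lu and Yau [19].

LEMMA 7. $\mathrm E_\pi\operatorname{Var}(f\mid H)\le L^C\,\mathrm E_\pi g$.

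PROOF. After revealing $H$, visit the nodes in a fixed order, revealing the loop through each, or that there is none. At every stage the conditional law is $\nu_\Phi$ for a frame $\Phi$. At a node not yet covered, the next frame is $\Phi_0$ if there is no loop, and $\Phi_\gamma$ if the short loop $\gamma$ is found. Each $\Phi_\gamma$ is adjacent to $\Phi_0$, and $\Pr(\Phi_0)\ge\frac1{16}$ by Lemma 2(i). So the conditional variance of the martingale increment is at most
$$\sum_\gamma\Pr(\Phi_\gamma)(\nu_{\Phi_\gamma}f-\nu_{\Phi_0}f)^2\le16\,\nu_\Phi g .$$
Take expectations and sum over the nodes. □

Write $F(H):=\mathrm E_\pi[f\mid H]$. Call $H$ *regular* if it contains no junction of scale $r$. The following estimate for the projection is proved in Section 4.

PROPOSITION 8. $\displaystyle\sum_{H\ne\varnothing\ \mathrm{regular}}\pi(H)F(H)^2\le e^{CR}\,\mathrm E_\pi g+o(1)\,\mathrm E_\pi f^2$.

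PROOF OF THEOREM 1. Subtract a constant from $f$ so that $F(\varnothing)=0$. We have
$$\mathrm E_\pi f^2=\mathrm E_\pi\operatorname{Var}(f\mid H)+\sum_{H\neq\varnothing}\pi(H)F(H)^2 .$$
The irregular $H$ contribute at most $\mathrm E_\pi[f^2;J_r]$, by Jensen's inequality. Lemma 7, Proposition 8 and (6) now give $\mathrm E_\pi f^2\le e^{CR}\mathrm E_\pi g+o(1)\mathrm E_\pi f^2$. Substitute (5). Since $\theta_3$ is chosen last, $e^{CR}\delta=o(1)$. Therefore
$$\operatorname{Var}_\pi f\le\mathrm E_\pi f^2\le2e^{C(R+w)}\mathcal E(f,f),$$
and $R+w=O(\ln L)$. □

**4. The projection: moving a long loop.** Let $H\neq\varnothing$ be regular. We use regularity through the following property.

(S) *If two nodes of $H$ are within distance $\rho$, they lie on the same loop, and one of the two arcs joining them has diameter at most $4r$.*

Indeed, otherwise we have two disjoint loops, or two arcs with disjoint interiors, each of which starts and ends within $\rho$ of the first node and travels more than $2r$ away from it. Each supplies two paths of a junction.

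Choose an oriented loop $\Gamma$ of $H$, and let $H_0$ consist of the other loops. Here and below, all choices are made by a fixed rule. We use interval notation for arcs of $\Gamma$.

A *surgery* deletes at most $C$ disjoint open arcs of $\Gamma$, called *gaps*, each with diameter greater than $4r$ and at most $CR$. It then translates each remaining closed arc, called a *strand*, by a lattice vector. If there are no gaps, it translates $\Gamma$ as a whole. We require that

- the translated strands and $H_0$ are pairwise disjoint; and
- translation reduces the weight $q$ of each strand by a factor of at most 8.

The second requirement is automatic on the torus. Let $S$ be the union of $H_0$ and the translated strands. We join up the ends of the strands by a sum $\psi$ of at most $C$ paths of length at most $CR$, chosen so that $S\oplus\psi\in\Omega$. The frame of the surgery consists of the nodes of $S$ and the state $S\oplus\psi$.

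The *label* of a surgery lists the translation vectors, the two ends of each gap with their neighbors inside the gap, and a node of $\Gamma$ if there are no gaps. There are at most $L^C$ labels. The *chord* of a gap is the displacement between its ends.

LEMMA 9. *Assign one surgery to each of a family of regular $H$, and let $\eta$ be a gas on $\widehat G-S$. For a fixed label, with chords $v_j$, and any subgraph $\omega$,*
$$\sum_{H\text{ with this label}}\pi(H)\Pr(S\cup\eta=\omega)\le C\,\frac{\operatorname{wt}(\omega)}{Z_\Omega}\prod_je^{-\tau(v_j)}. \tag{7}$$
*Consequently the frames $\Phi(H)$ of these surgeries satisfy $\sum_H\pi(H)\nu_{\Phi(H)}\le e^{CR}\pi$. If there are no gaps, $e^{CR}$ may be replaced by $L^C$.*

PROOF. The edges of $S$ form the paths and long loops of $\omega$. So $\omega$ and the label determine $S$ and $\eta$. They also determine the system $S^\circ$ consisting of $H_0$ and the untranslated strands. Only the gaps remain to be chosen, and each lies in a known block. Lemma 2(ii) and (4) give
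$$\sum_Hq(H)\le C\,q(S^\circ)\prod_je^{-\tau(v_j)}.$$

By (S), the strands of $S^\circ$ are more than $\rho$ from each other and from $H_0$. Lemma 2(iv) therefore bounds $q(S^\circ)$ by $C$ times the product of the weights of $H_0$ and of the strands. The two requirements on a surgery, with Lemma 2(i), bound this product by $Cq(S)$.

Finally, $\pi(H)\le q(H)Z_{\widehat G}/Z_\Omega$, and $\eta$ has probability at most $2\operatorname{wt}(\eta)/Z_{\widehat G-S}$. Multiplying gives (7). For the consequence, note that there are at most $e^{CR}$ possibilities for $\psi$, and that $\operatorname{wt}(\omega)\le e^{CR}\operatorname{wt}(\omega\oplus\psi)$. □

For each $H$ we shall construct at most $L^C$ surgeries with successively adjacent frames, starting with the surgery that does nothing. Since $R$ is much smaller than $w$, a change within distance $CR$ of one site yields an adjacent frame. Such a change also preserves winding numbers modulo 2, so we stay in $\Omega$. Let $\Phi_*(H)$ be the last frame. Cauchy–Schwarz along the sequence and Lemmas 6 and 9 give
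$$\sum_H\pi(H)F(H)^2\le e^{CR}\,\mathrm E_\pi g+2\sum_H\pi(H)\,\nu_{\Phi_*(H)}(f^2). \tag{8}$$
It remains to arrange that the last sum obeys the bound in Proposition 8. There are three cases, of which only the first arises in the box.

4.1. *A loop that turns.* The *exit* of a node $y$ of $\Gamma$ is the first later node at distance at least $R$ from $y$. Fix $a\in\Gamma$, let $b$ be its exit, and put $v=b-a$. Let $c_0=1/(2\sqrt d)$. Choose a signed coordinate vector $e$ so that the *height* $h(y):=y\cdot e$ satisfies $h(v)\ge2c_0R$. On the torus, heights are measured along a lift of $\Gamma$ to $\mathbb Z^d$.

The norm $\tau$ is smooth, strictly convex and even in $h$. So its derivative in direction $e$ has the sign of $h$. By homogeneity and compactness, we can fix $c_1>0$ and then $\kappa\in(0,c_0]$ such that
$$\partial_e\tau(y)\ge2c_1\ \text{ if } h(y)\ge \tfrac{c_0}2|y|,\qquad \partial_e\tau(y)\le c_1\ \text{ if } h(y)\le\tfrac{4\kappa}{c_0}|y|. \tag{9}$$

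Call $u\in[b,a)$ *turning* if there is $u'\in(u,a]$, no later than the exit of $u$, with
$$|u'-u|\ge c_0R,\qquad h(u'-u)\le\kappa R .$$
Let $b_0=b,b_1,b_2,\dots$ be successive exits within $[b,a]$. Suppose that $y\in[b,a]$, that no node of $[b,y)$ is turning, and that $b_k$ is the last of these exits in $[b,y]$. Each of the first $k$ steps rises by more than $\kappa R$, and the descent from $b_k$ to $y$ is at most $c_0R$. Hence
$$h(y)\ge h(b)+k\kappa R-c_0R\ge h(a)+c_0R+k\kappa R. \tag{10}$$

In the box, such a $y$ must have its exit in $(y,a]$. Otherwise $|y-a|<R$, so (10) gives $k\le1/\kappa$, and $\Gamma$ has diameter at most $CR<w$. Taking $y=a$ shows that in the box a turning node always exists.

Suppose now that a turning node exists. Let $u$ be the first, let $u'$ be as above, and put $v'=u'-u$. Let $s=\lfloor\rho/2\rfloor$ and $t=-se$. We shall lower the arc $[b,u]$ by $s$, one node at a time.

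For $y$ running from $b$ to $u$, let $y'$ be the earlier of $u'$ and the exit of $y$. Take the surgery with gaps $(a,b)$ and $(y,y')$ that translates $[b,y]$ by $t$ and leaves $[y',a]$ in place. Join the ends across each gap by a shortest path. Both gaps have diameter at least $c_0R-2>4r$. By (S) the strands were more than $\rho$ apart, and more than $\rho$ from $H_0$, so they remain disjoint. Successive frames are adjacent.

In the box we must also check the weight of the strand $\gamma=[b,y]$. Normalize the height so that the box is $0\le h\le L$. By (10), $\gamma$ has height at least $c_0R\ge s$, so $\gamma+t$ lies in the box. If $u=b$, then $\gamma$ is a single node and Lemma 2(i) suffices. Otherwise, every node of $[b,u)$ has an exit more than $\kappa R$ above it, so $\gamma$ has height at most $L-\kappa R+1$. Let $X_-$ and $X_+$ be the sets of nodes with $h<s$ and $h>L-s$. Translation by $t$ maps $\widehat G-X_-$ onto $\widehat G-X_+$, and $\gamma+t$ is at distance at least $\kappa R\ge\rho$ from $X_+$. By Lemma 2(i) and (iv),
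$$q(\gamma)\le q_{\widehat G-X_-}(\gamma)=q_{\widehat G-X_+}(\gamma+t)\le2q(\gamma+t).$$

The last surgery has $y=u$ and $y'=u'$. A sample from its frame is $\xi=\omega\oplus\psi_1\oplus\psi_2$. Here $\omega=S\cup\eta$, the path $\psi_1$ joins $a$ to $b+t$, and $\psi_2$ joins $u+t$ to $u'$. Let $Q_1$ and $Q_2$ be the blocks of sites within $\ell_\infty$ distance $2R$ of $a$ and of $u$. Starting from $\omega$, close $a,b+t$ in $Q_1$ to obtain $\omega_1$. Then close $u+t,u'$ in $Q_2$ to obtain $\xi_2$. Put $\xi_1=\omega_1\oplus\psi_2$.

The states $\xi,\xi_1$ agree outside $Q_1$, and $\xi_1,\xi_2$ agree outside $Q_2$. Therefore
$$f(\xi)^2\le6\big(g(\xi)+g(\xi_1)+g(\xi_2)\big)+3f(\xi_2)^2 .$$
Sum over $H$ with weights $\pi(H)$. By Lemmas 3 and 9, the laws of $\xi$ and $\xi_1$ are then at most $e^{CR}\pi$. For $\xi_2$ we keep the exponential rates. By (7), Lemma 3 and (4), each label contributes at most
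$$\exp\{\tau(v-se)-\tau(v)+\tau(v'+se)-\tau(v')+o(R)\}\,\pi .$$
Since $s\le\kappa R/20$, the bounds (9) apply along both segments, and the exponent is at most $-c_1s+o(R)$. Now $s$ is a fixed fraction of $R$, there are at most $L^C$ labels, and $\theta_1$ is large. So the law of $\xi_2$ is at most $o(1)\pi$. With (8), this proves the required bound for the $H$ in this case.

4.2. *Several loops on the torus.* Suppose that $\Gamma$ has no turning node and $H_0\ne\varnothing$. Translate $\Gamma$ by unit steps $t_0=0,t_1,\dots,t_k$, where $k\le dL$, until it first comes within distance $\rho$ of $H_0$. All these translates are more than $\rho-1$ from $H_0$.

To pass from $\Gamma+t_j$ to $\Gamma+t_{j+1}$, let $y$ run from $b$ for as long as its exit $y'$ lies in $(y,a]$. Use the gaps $(a,b)$ and $(y,y')$, and the strands $[b,y]+t_{j+1}$ and $[y',a]+t_j$. These strands are disjoint by (S). The first frame is adjacent to that of $\Gamma+t_j$. At the last $y$, the arc $[y,a]$ has diameter at most $CR$, so the last frame is adjacent to that of $\Gamma+t_{j+1}$.

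The final surgery has no gaps, and $H_0\cup(\Gamma+t_k)$ contains a junction of scale $r$. By Lemma 9, the last sum in (8) is at most $L^C\mathrm E_\pi[f^2;J_r]$. Apply (6).

4.3. *A single winding loop.* There remains the case $H=\Gamma$ on the torus, with no turning node. Cut $\Gamma$ at $a,b_0,b_1,\dots$ into *pieces* $\gamma_1,\dots,\gamma_N$, with displacements $v_1,\dots,v_N$. Each piece stays within $R+1$ of its start, and all but possibly the last rise by at least $\kappa R$. By (10), $\Gamma$ winds. Its winding numbers are even, because short loops do not wind. Thus
$$v_1+\dots+v_N=2Lm,\qquad m\in\mathbb Z^d\setminus\{0\},$$
and $N\ge L/(R+1)$. We shall reorder the pieces until the loop comes close to itself.

Given an ordering of the pieces, lay them end to end in $\mathbb Z^d$, starting from $a$, and repeat periodically. Let $P_j$, for $j\in\mathbb Z$, be the start of the $j$th piece, so that $P_{j+N}=P_j+2Lm$. In any ordering,
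$$h(P_{j+k})-h(P_j)\ge k\kappa R/2-2R\qquad(k\ge0). \tag{11}$$
Say that the ordering has a *contact* if some difference $P_j-P_i$ lies within $(d+10)(R+1)$ of a vector of $L\mathbb Z^d$ that is not an integer multiple of $2Lm$.

The Hobby–Rice theorem [16] states that, given $d$ integrable functions on an interval, one can cut the interval at $d$ or fewer points and divide the parts into two classes on which each function has equal integrals. Apply it to the step function on $[0,N]$ with values $v_k$, and round the cuts to integers. We obtain a union $I$ of at most $d+1$ intervals of indices with
$$\Big|\sum_{k\in I}v_k-Lm\Big|\le d(R+1).$$
An ordering that begins with the pieces in $I$ has a contact. Move these pieces to the front, one after another in increasing order, by adjacent transpositions. Stop at the first ordering that has a contact. This takes at most $N^2$ steps.

A *break* in an ordering is the base point, or a place where the consecutive pieces are not of the form $\gamma_k,\gamma_{k+1}$. Each of our orderings has at most $C$ breaks. Its surgery deletes the $M=\lceil10/\kappa\rceil$ pieces on either side of each break, and translates the surviving pieces to their new positions. In place of the deleted pieces, $\psi$ follows their points $P_j$ by shortest paths. Each gap consists of between $2M$ and $CM$ pieces, so its diameter is in the permitted range. A transposition changes the frame only within distance $CR$ of one site. The frame of the initial ordering is adjacent to that of $\Gamma$.

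We must check that the strands are disjoint. In $\mathbb Z^d$, distinct strands are separated by at least $2M$ pieces, so by (11) they occupy disjoint ranges of height. An intersection on the torus would therefore put some $P_j-P_i$ within $2(R+1)$ of a vector of $L\mathbb Z^d$ that is not a multiple of $2Lm$. A transposition changes each such difference by at most $4(R+1)$, so the preceding ordering would already have had a contact. In the initial ordering the strands are parts of $\Gamma$, and are certainly disjoint.

Now consider the last ordering, with a contact between $P_i$ and $P_j$, and let $z$ be the image of $P_i$ on the torus. Consider the scales $\ell_k=(4/\varepsilon)^k\ell$ for $0\le k\le C$, and the annuli about $z$ with radii $\varepsilon\ell_k-1$ and $\ell_k+1$. In their new positions, the deleted pieces and $\psi$ lie in a bounded number of balls of radius $CR$. Since $\ell$ is much larger than $R$, each ball meets at most one annulus. So some annulus meets none of them.

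Follow the pieces forward and backward from $P_i$ and from $P_j$. By (11), all four routes cross this annulus within $O(\ln L)$ pieces. They use distinct pieces: if $j-i$ were $O(\ln L)$ modulo $N$, then $P_j-P_i$ would be within $o(L)$ of a multiple of $2Lm$, contrary to the definition of a contact. The crossings lie on strands, and are unaffected by $\psi$ and by the gas. Hence every sample from the last frame has a junction of scale $\ell_k$.

By Lemma 9 and (6), the last sum in (8) is at most
$$e^{CR}\sum_k\mathrm E_\pi[f^2;J_{\ell_k}]\le e^{CR}\big(\mathrm E_\pi g+e^{-c\ell}\,\mathrm E_\pi f^2\big).$$
As $\theta_2$ is large in terms of $\theta_1$, we have $e^{CR-c\ell}=o(1)$. This completes the proof of Proposition 8. □

**5. Higher temperatures.** When $x\ge x_c$, closing a distant pair of nodes is cheap, and a much shorter argument is available in the box.

THEOREM 10. *Let $G$ be the box, with $d\ge3$. If $x>x_c$, then $\lambda\ge L^{-C}$. If $x=x_c$, then $\lambda\ge\exp(-C\ln^3L)$.*

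For a block $Q$, put $V(Q):=\mathrm E_\pi(f-\mathrm E_Qf)^2$ and $\varphi(Q):=\min_{a,b\in Q}\langle a,b\rangle_Q$. Fix a coordinate $h$. A *slab* of thickness $m$ is the part of $Q$ on which $h$ lies in an interval of length $m$.

LEMMA 11. *Let $m\ge4$, and let $Q$ have side at least $3m$ in direction $h$. If $\varphi\ge\varphi_0$ on $Q$ and on its slabs of thickness $m$, then $V(Q)\le L^C\varphi_0^{-2}\max V(Q')$, where $Q'$ ranges over its slabs of thickness $3m$.*

PROOF. Work in $G$, condition on the edges outside $Q$, and let the conditional law be $\pi_Q=\operatorname{wt}/Z_Q(T)$. Take independent samples $\xi,\xi'$ and decompose $D=\xi\oplus\xi'$ into cycles. We unwind each cycle from both ends, as in the mountain climbing problem [14].

Split the cycle into arcs $(y_i)$ and $(y'_j)$ from a lowest vertex to a different, highest vertex. In the rectangle of pairs $(i,j)$, the function $h(y_i)-h(y_j')$ is nonnegative on one boundary arc between the initial and final corners, and nonpositive on the other. It changes by at most 2 under a step, even a diagonal one. So the pairs at which its modulus exceeds 1 contain no path, with diagonal steps allowed, joining the two boundary arcs. By planar duality, the two corners are joined by a nearest-neighbor path along which the modulus is at most 1.

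Doing this for each cycle gives subsets $\varnothing=D_0,D_1,\dots,D_n=D$ of $D$, determined by $D$, with $n\le L^C$. Consecutive subsets differ in one edge. Each $\partial D_j$ is empty or is a pair $\{a,b\}$ whose heights differ by at most 1.

The map $(\xi,\xi')\mapsto(\xi\oplus D_j,\xi'\oplus D_j)$ is a weight-preserving injection. So on the event $\partial D_j=\{a,b\}$, the law of $\xi\oplus D_j$ is at most
$$\operatorname{wt}\cdot Z_Q(T\oplus\{a,b\})/Z_Q(T)^2\le\varphi_0^{-1}\operatorname{wt}/Z_Q(T).$$
Close $a,b$ in a slab of thickness $m$ to obtain $\xi_j$, doing nothing if $\partial D_j$ is empty. By Lemma 3, the law of $\xi_j$ is at most $L^C\varphi_0^{-2}\pi_Q$. Consecutive $\xi_j$ agree outside a slab $Q'$ of thickness $3m$, and so have the same value of $\mathrm E_{Q'}f$. Apply Cauchy–Schwarz along the sequence and average over the conditioning. □

PROOF OF THEOREM 10. Suppose $x>x_c$. Pisztora [25], with Bodineau's identification of the slab threshold [5], gives the following for the associated random-cluster model on a cube of large side $m$, with any boundary condition. Except with probability $e^{-cm}$, some open cluster touches all faces of the cube and contains every open path of diameter at least $m/4$.

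Take $m$ to be a large multiple of $\ln L$, and let $Q$ be a block with all sides at least $m$. With probability at least $\frac12$, this event holds in every cube of side $m$ in $Q$, and the crossing clusters are then all connected. Thus, for any $a,b\in Q$, some sites $a',b'$ within $Cm$ of $a,b$ have $\langle a',b'\rangle_Q\ge L^{-C}$. By (2), $\varphi(Q)\ge L^{-C}$. Apply Lemma 11 once in each direction, starting from $V(G)=\operatorname{Var}_\pi f$, and finish with Lemma 4.

Suppose $x=x_c$. By the Simon–Lieb criterion [10], the free two-point function in a cube of radius $k$, from the center to some site of a face, is at least $ck^{1-d}$. Reflect in that face and use (2). It follows that $\langle a,b\rangle_Q\ge ck^{2-2d}$ whenever $b-a$ is $2k$ times a coordinate vector and both sites are at least $k$ from the faces of $Q$.

In a block of bounded aspect ratio, any two sites are joined by $O(\ln L)$ such steps and $O(1)$ unit steps: move inward through doubling scales, and adjust the position at the center. Hence $\varphi(Q)\ge\exp(-C\ln^2L)$. Apply Lemma 11 repeatedly to the longest side, with $m$ a quarter of that side, rounded down. The aspect ratios stay bounded, and after $O(\ln L)$ applications all sides are bounded. Finish with Lemma 4. □

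**6. Examples.** Place a spin $\sigma_p=\pm1$ on each plaquette of $G$, and give a configuration the weight
$$\exp\Big(\beta\sum_e\prod_{p\ni e}\sigma_p\Big).$$
Let $\xi(\sigma)$ be the sum of the plaquettes with spin $-1$. It is the set of edges at which the product is $-1$. Under single-spin heat-bath dynamics, $\xi(\sigma)$ performs the plaquette chain with $x=e^{-2\beta}$.

COROLLARY 12. *Let $e^{-2\beta}<x_c$. In the box, the spin dynamics has spectral gap at least $L^{-C}$. On the torus, at most $2^{\binom d2}$ of its relaxation rates, counted with multiplicity and including zero, are smaller than $L^{-C}$.*

PROOF. The sets of plaquettes with sum zero form a group $\mathcal K$. It acts by flipping spins and commutes with the dynamics, so we may treat each of its characters separately. Let $\mathcal K_0$ be the subgroup generated by the boundaries of unit 3-cubes. The quotient $\mathcal K/\mathcal K_0$ is trivial in the box, and has order $2^{\binom d2}$ on the torus.

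If the character is nontrivial on $\mathcal K_0$, then some six flips change the sign of $f$, and $\mathcal E(f,f)\ge c\,\mathrm Ef^2$. For any character, $|f|$ is a function of $\xi$, so
$$\mathcal E(f,f)\ge\mathcal E(|f|,|f|)\ge\lambda\operatorname{Var}|f| .$$
Suppose one character had orthonormal real eigenfunctions $f_1,f_2$ with rates at most $\lambda/6$. Every $f=f_1\cos\theta+f_2\sin\theta$ would then satisfy $\mathrm E|f|\ge\sqrt{5/6}$. But the average of $\mathrm E|f|$ over $\theta$ is $\frac2\pi\mathrm E(f_1^2+f_2^2)^{1/2}\le2\sqrt2/\pi<\sqrt{5/6}$. So each character of $\mathcal K/\mathcal K_0$ contributes at most one small rate. □

6.1. *The planar Ising model.* For $d=2$, the spin system in the box is the Ising model with plus boundary condition, and $e^{-2\beta}<x_c$ means $\beta>\beta_c$. We recover the theorem of Ganguly and Gheissari [13].

6.2. *Ising gauge theory.* For $d=3$, the plaquettes of $G$ are the links of the dual lattice, and the spin system is Wegner's gauge theory. The condition $e^{-2\beta}<x_c$ describes its whole deconfined phase. The proof of Corollary 12 applies equally with Theorem 10 in place of Theorem 1. So Glauber dynamics in the box mixes in polynomial time at every noncritical temperature, and in quasi-polynomial time at the critical one. On the torus, in the deconfined phase, there are at most eight slow modes, one for each topological sector.

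6.3. *The four-dimensional toric code.* Here $G$ is the torus with $d=4$. There is a qubit on each plaquette, and there are parity checks on the edges and on the 3-cubes. Under the standard thermal dynamics with single-qubit $X$ and $Z$ couplings [3], the two sets of violated checks evolve as independent classical chains. Each is the plaquette chain, on $G$ or on its dual, up to bounded changes in the rates. By Theorem 1, the syndrome reaches equilibrium in polynomial time from every initial state, at every temperature below the critical one. This includes the temperatures at which the encoded qubits are known to survive for an exponential time [3, 8].

## REFERENCES

[1] AIZENMAN, M., BARSKY, D. J. and FERNÁNDEZ, R. (1987). The phase transition in a general class of Ising-type models is sharp. *J. Statist. Phys.* **47** 343–374.

[2] AIZENMAN, M. (1982). Geometric analysis of $\varphi^4$ fields and Ising models. *Comm. Math. Phys.* **86** 1–48.

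[3] ALICKI, R., HORODECKI, M., HORODECKI, P. and HORODECKI, R. (2010). On thermal stability of topological qubit in Kitaev's 4D model. *Open Syst. Inf. Dyn.* **17** 1–20.

[4] BERGAMASCHI, T., GHEISSARI, R. and LIU, Y. (2025). Rapid mixing for Gibbs states within a logical sector: a dynamical view of self-correcting quantum memories. arXiv:2507.10976.

[5] BODINEAU, T. (2005). Slab percolation for the Ising model. *Probab. Theory Related Fields* **132** 83–118.

[6] CAMPANINO, M., IOFFE, D. and VELENIK, Y. (2003). Ornstein–Zernike theory for finite range Ising models above $T_c$. *Probab. Theory Related Fields* **125** 305–349.

[7] COLLEVECCHIO, A., GARONI, T. M., HYNDMAN, T. and TOKAREV, D. (2016). The worm process for the Ising model is rapidly mixing. *J. Statist. Phys.* **164** 1082–1102.

[8] DENNIS, E., KITAEV, A., LANDAHL, A. and PRESKILL, J. (2002). Topological quantum memory. *J. Math. Phys.* **43** 4452–4505.

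[9] DIACONIS, P. and SALOFF-COSTE, L. (1996). Logarithmic Sobolev inequalities for finite Markov chains. *Ann. Appl. Probab.* **6** 695–750.

[10] DUMINIL-COPIN, H. and TASSION, V. (2016). A new proof of the sharpness of the phase transition for Bernoulli percolation and the Ising model. *Comm. Math. Phys.* **343** 725–745.

[11] FISHER, M. E. (1966). On the dimer solution of planar Ising models. *J. Math. Phys.* **7** 1776–1781.

[12] FRIEDLI, S. and VELENIK, Y. (2017). *Statistical Mechanics of Lattice Systems.* Cambridge Univ. Press.

[13] GANGULY, S. and GHEISSARI, R. (2026). Polynomial mixing for 2D Ising with plus boundary conditions. arXiv:2611.31180.

[14] GOODMAN, J. E., PACH, J. and YAP, C. K. (1989). Mountain climbing, ladder moving, and the ring-width of a polygon. *Amer. Math. Monthly* **96** 494–510.

[15] HANGLEITER, D., JU, N. and VAZIRANI, U. (2025). Code Swendsen–Wang dynamics. arXiv:2510.08446.

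[16] HOBBY, C. R. and RICE, J. R. (1965). A moment problem in $L_1$ approximation. *Proc. Amer. Math. Soc.* **16** 665–670.

[17] JERRUM, M. and SINCLAIR, A. (1993). Polynomial-time approximation algorithms for the Ising model. *SIAM J. Comput.* **22** 1087–1116.

[18] JERRUM, M., SON, J.-B., TETALI, P. and VIGODA, E. (2004). Elementary bounds on Poincaré and log-Sobolev constants for decomposable Markov chains. *Ann. Appl. Probab.* **14** 1741–1765.

[19] LU, S. L. and YAU, H.-T. (1993). Spectral gap and logarithmic Sobolev inequality for Kawasaki and Glauber dynamics. *Comm. Math. Phys.* **156** 399–433.

[20] LUBETZKY, E., MARTINELLI, F., SLY, A. and TONINELLI, F. L. (2013). Quasi-polynomial mixing of the 2D stochastic Ising model with "plus" boundary up to criticality. *J. Eur. Math. Soc.* **15** 339–386.

[21] MALACAN, A. (2026). Slow and rapid mixing in $\mathbb Z_2$ hyperlattice gauge theory. arXiv:2611.19051.

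[22] MARTINELLI, F. (1994). On the two-dimensional dynamical Ising model in the phase coexistence region. *J. Statist. Phys.* **76** 1179–1246.

[23] MARTINELLI, F. and TONINELLI, F. L. (2010). On the mixing time of the 2D stochastic Ising model with "plus" boundary conditions at low temperature. *Comm. Math. Phys.* **296** 175–213.

[24] PFISTER, C.-E. and VELENIK, Y. (1999). Interface, surface tension and reentrant pinning transition in the 2D Ising model. *Comm. Math. Phys.* **204** 269–312.

[25] PISZTORA, A. (1996). Surface order large deviations for Ising, Potts and percolation models. *Probab. Theory Related Fields* **104** 427–466.

[26] WEGNER, F. J. (1971). Duality in generalized Ising models and phase transitions without local order parameters. *J. Math. Phys.* **12** 2259–2272.
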